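\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Tanner's law for shear-thinning droplets]{Tanner's law for a degenerate shear-thinning thin-film equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long-time behaviour of droplets governed by the no-slip thin-film equation for an Ellis fluid. For every flow behaviour exponent $\alpha>1$ and every compactly supported initial height with finite surface energy, weak solutions with zero contact angle exist globally. Each of them converges after rescaling to a single parabolic cap, and the ends of its support are asymptotic to $\pm(441\,aM^3t/(40\log t))^{1/7}$. Here $M$ is the mass, and $a$ depends only on the surface tension and the viscosity at zero shear. This is Tanner's law with its logarithmic correction and its sharp constant. No small parameter is involved, and the same law holds for a whole class of shear-thinning fluids. The proof uses no entropy estimate. It compares the dissipation with the speed of a weighted mean of Lagrangian particles, by means of a sharp inequality whose extremal is Voinov's profile.
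\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the behaviour for large times of solutions to the free-boundary problem
\begin{equation}\label{eq:Ellis}
\begin{cases}
u_t+a\bigl(u^3\bigl[1+|b\,u\,u_{xxx}|^{\alpha-1}\bigr]u_{xxx}\bigr)_x=0 & \text{in }\{u>0\},\\
u_x=0,\quad\text{no flux} & \text{on }\partial\{u>0\},\\
u(0,\cdot)=u_0 & \text{in }\R .
\end{cases}
\end{equation}
The unknown $u(t,x)\ge0$ is the height of a liquid droplet that spreads by capillarity on a dry, completely wettable substrate. The liquid does not slip, and it obeys the Ellis law with flow behaviour exponent $\alpha>1$. The constants $a,b$ are positive.

The main reason for studying \eqref{eq:Ellis} is the paradox of \textsc{Huh} and \textsc{Scriven} \cite{HS}: a Newtonian contact line cannot move without slip at a finite rate of dissipation. For the Newtonian thin-film equation, pinning of the contact line was recently proved by \textsc{Kn\"upfer}, \textsc{Roodenburg} and \textsc{Vel\'azquez} \cite{KRV} for limits of positive solutions. Real droplets do spread. Their speed is proportional to the cube of the apparent contact angle, up to a logarithm, as found by \textsc{Voinov} \cite{V} and \textsc{Tanner} \cite{Ta}. \textsc{Weidner} and \textsc{Schwartz} \cite{WS} proposed the Ellis law as a way to remove the paradox while keeping the no-slip condition. This raises the question whether the droplets of \eqref{eq:Ellis} do spread according to Tanner's law. \textsc{Ansini} and \textsc{Giacomelli} \cite{AG02} predicted that they do, from an analysis of travelling waves and quasi-self-similar profiles in the limit of Newtonian rheology.

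\medskip

The rigorous theory of the evolution \eqref{eq:Ellis} has so far dealt with positive films. \textsc{Lienstromberg} and \textsc{M\"uller} \cite{LM} constructed unique local strong solutions, and \textsc{Jansen}, \textsc{Lienstromberg} and \textsc{Nik} \cite{JLN} proved that flat films are exponentially stable. More is known for pure power-law fluids. We mention the existence theory and the upper bounds on the support in \cite{AG04}, the gradient-flow approach of \cite{GJL}, and the strong solutions with a contact line of \cite{GLN}. Power-law fluids have no Newtonian plateau, however, and their spreading exponent depends on $\alpha$.

Rigorous results on Tanner's law concern Newtonian fluids with a small slip length. \textsc{Giacomelli} and \textsc{Otto} \cite{GO} bounded an apparent support from above and below, up to constant factors and in an intermediate range of times. \textsc{Giacomelli}, \textsc{Gnann} and \textsc{Otto} \cite{GGO} treated travelling waves. \textsc{Delgadino} and \textsc{Mellet} \cite{DM} showed that in the limit of vanishing slip the apparent support spreads at least with Tanner's speed. Their argument relies on entropy estimates, which are not available for \eqref{eq:Ellis} in general, cf.\ \cite{LN}.

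\medskip

In this paper we answer the question for all $\alpha>1$ and all droplets. We show that every weak solution of \eqref{eq:Ellis} with compactly supported initial height of mass $M$ satisfies
\begin{equation}\label{eq:law}
\sup\supp u(t)\sim-\inf\supp u(t)\sim s(t):=\Bigl(\frac{441}{40}\,\frac{aM^3\,t}{\log t}\Bigr)^{1/7},\qquad t\to\infty,
\end{equation}
and that its shape tends to a parabola. The initial height may consist of infinitely many droplets. The law describes the true free boundary, and it is the final behaviour of a fixed equation. Shear thinning is what allows the contact line to move, and yet neither $\alpha$ nor $b$ appears in \eqref{eq:law}.

The constant has the following origin, for $a=1$. A parabola of half-width $s$ has the contact angle $\theta=3M/(2s^2)$. Near its edge the flow is Newtonian between the heights $t^{-6/7}$ and $t^{-1/7}$, whose ratio has the logarithm $L=\frac57\log t$. Voinov's relation $\dot s=\theta^3/(3L)$ then gives \eqref{eq:law}.

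To prove this we label the fluid particles by mass, as in \cite{KRV}. We measure the width $\ell$ of the droplet by a mean of the particle positions with a specific weight, spread over all Newtonian scales. For this weight the dissipation of an arbitrary profile dominates the work done against $\dot\ell$, with the sharp constant. Equality holds asymptotically only for a single parabola with Voinov's profile at both edges. As a result the product of the surface energy and $\ell^3$ is an asymptotic Lyapunov functional.

\medskip

The paper is organised as follows. Section \ref{sec:model} introduces the class of fluids and the notion of solution, and it contains the main theorems. Section \ref{sec:static} collects estimates for a single profile. Solutions are constructed in Section \ref{sec:existence}. In Section \ref{sec:fsp} we show that every solution satisfies the energy identity and has finite speed of propagation. The sharp bound for the dissipation is the subject of Section \ref{sec:sharp}, and in Section \ref{sec:proof} we deduce \eqref{eq:law}.

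\section{The thin-film problem for a shear-thinning droplet}\label{sec:model}

\textsc{Constitutive law.} In the lubrication approximation the shear stress at height $z$ is $\sigma u_{xxx}(u-z)$, where $\sigma$ is the surface tension, see \cite[Section 2]{LM}. Let $\Gamma$ be the shear rate as a function of the shear stress. Then the film height satisfies
\begin{equation}\label{eq:TF}
u_t+J_x=0,\qquad J=u^2\Phi(\tau),\qquad\tau=uu_{xxx},
\end{equation}
with $\Phi(\tau)=\int_0^1y\,\Gamma(\sigma\tau y)\,dy$. We assume that $\Phi:\R\to\R$ is continuous, odd and strictly increasing, and that for some $a>0$, $\alpha>1$ and $C\ge1$
\begin{equation}\label{eq:Phi}
\lim_{\tau\to0}\frac{\Phi(\tau)}{\tau}=a,\qquad\max\{a\tau,\,C^{-1}\tau^\alpha\}\le\Phi(\tau)\le C(\tau+\tau^\alpha)\quad\text{for }\tau\ge0 .
\end{equation}
Here $a=\sigma/(3\mu_0)$, where $\mu_0$ is the viscosity at zero shear. Problem \eqref{eq:Ellis} is the case $\Phi(\tau)=a(1+|b\tau|^{\alpha-1})\tau$. The shear-thinning laws of Carreau and Cross, with vanishing viscosity at infinite shear, also satisfy \eqref{eq:Phi}.

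\medskip

\textsc{Weak solutions.} Throughout, $u_0\in H^1(\R)$ is non-negative and compactly supported, with $M=\int u_0\,dx>0$. The surface energy and the dissipation are
\[
E=\frac12\int_\R u_x^2\,dx,\qquad D=\int_{\{u>0\}}u\,\tau\,\Phi(\tau)\,dx .
\]

\begin{definition}\label{def:weak}
A continuous function $u:[0,\infty)\times\R\to[0,\infty)$ with $u(0)=u_0$ is a \emph{weak solution} if the following holds for every $T>0$.
\begin{itemize}
\item[(i)] $u\in L_\infty(0,T;H^1(\R)\cap L_1(\R))$, and $u(t)\in C^1(\R)$ for almost every $t$.
\item[(ii)] $u_{xxx}\in L_{1,\mathrm{loc}}(\{t>0,\,u>0\})$ and $D\in L_1(0,T)$.
\item[(iii)] Equation \eqref{eq:TF} holds in $\mathcal D'((0,\infty)\times\R)$, where $J=0$ on $\{u=0\}$.
\end{itemize}
\end{definition}

Since $u\ge0$, the condition $u(t)\in C^1(\R)$ expresses the zero contact angle. No energy inequality is assumed.

\begin{theorem}\label{th:existence}
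There exists a weak solution. Every weak solution conserves mass, satisfies $E(t)+\int_0^tD=E(0)$ for all $t\ge0$, and has bounded support on bounded time intervals.
\end{theorem}

\begin{theorem}[Tanner's law]\label{th:main}
Let $u$ be any weak solution and let $s(t)$ be given by \eqref{eq:law}. Then, as $t\to\infty$,
\[
\frac{\sup\supp u(t)}{s(t)}\longrightarrow1,\qquad\frac{\inf\supp u(t)}{s(t)}\longrightarrow-1,
\]
and
\[
s(t)\,u\bigl(t,s(t)\,\cdot\,\bigr)\longrightarrow\frac{3M}{4}(1-x^2)_+\quad\text{in }H^1(\R).
\]
\end{theorem}

\begin{remark}
By \cite{KRV} the conclusion fails for $\alpha=1$. We do not prove that weak solutions are unique. Nor do we decide whether the positive solutions of \cite{LM} can touch down in finite time; for Newtonian fluids this was recently excluded by \textsc{Hilder} and \textsc{Jansen} \cite{HJ}. Theorem \ref{th:main} does not depend on the answer to either question.
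\end{remark}

Rescaling time, we assume from now on that $a=1$. We write $A\lesssim B$ if $A\le CB$, where $C$ may depend on $\Phi$ and on fixed exponents. In Section \ref{sec:existence} it may also depend on $u_0$, and from Corollary \ref{cor:rough} on it may depend on the solution.

\section{Estimates for a single profile}\label{sec:static}

A \emph{profile} is a non-negative function $v\in C^1(\R)\cap H^1(\R)\cap L_1(\R)$ which belongs to $W^3_{1,\mathrm{loc}}(\{v>0\})$. A weak solution is a profile with $D<\infty$ at almost every time. On $\{v>0\}$ we put
\[
\tau=vv_{xxx},\qquad\hat\tau=\frac{(v_x^2+|vv_{xx}|)^{3/2}}{v},\qquad\Sigma=vv_{xx}-\tfrac12v_x^2 .
\]
Integrals involving these quantities are taken over $\{v>0\}$. Note that $\Sigma_x=\tau$. We write $\Sigma^-=\max\{-\Sigma,0\}$ and $m(x)=\int_{-\infty}^xv$.

The first lemma is an inequality of \textsc{Bernis} type \cite{B}, as in \cite{AG04}. We include a proof for our class of functions.

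\begin{lemma}\label{lem:Bernis}
For every $k>2$ and every profile,
\[
\int v\hat\tau^k\,dx\lesssim\int v|\tau|^k\,dx .
\]
The same holds on a circle, with a constant independent of its length.
\end{lemma}

\begin{proof}
Let $I$ be a component of $\{v_x>\eps\}$, where $\eps>0$. Since $v$ is bounded and $v_x$ vanishes at the zeros of $v$, the closure of $I$ is a compact subset of $\{v>0\}$. On $I$ we regard $w=(v_x^2-\eps^2)/2$ as a function of the height $v$. It vanishes at both ends, and $w''=v_{xxx}/v_x$. With $\beta=(3k-1)/2$, integration by parts and Hardy's inequality give
\begin{align*}
-\int v^{3-k}w^{\beta-1}w''\,dv&=\frac{4(\beta-1)}{\beta^2}\int v^{3-k}|(w^{\beta/2})'|^2\,dv+\frac{(3-k)(k-2)}{\beta}\int v^{1-k}w^\beta\,dv\\
&\ge\frac{(k-2)(k+3)}{2\beta^2}\int v^{1-k}w^\beta\,dv .
\end{align*}
By H\"older's inequality it follows that
\[
\int v^{1-k}w^\beta\,dv\lesssim\int v^{k+1}w^{(k-1)/2}|w''|^k\,dv\le\int_Iv|\tau|^k\,dx .
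\]
We sum over the components of $\{\pm v_x>\eps\}$ and let $\eps\to0$. This bounds $\int v^{1-k}|v_x|^{3k}\,dx$.

Next let $Q=vv_{xx}$, $j=3k/2$ and $W=v^{2-k}|Q|^{j-2}Qv_x$. Young's inequality yields
\begin{align*}
v^{k-1}W_x&=|Q|^j+\bigl(1+\tfrac k2\bigr)v_x^2|Q|^{j-2}Q+(j-1)|Q|^{j-2}v_x\,v\tau\\
&\ge\tfrac12|Q|^j-C|v_x|^{3k}-C|v\tau|^k .
\end{align*}
The function $W$ has the sign of $(v_x^2)_x$. At a finite end of a component of $\{v>0\}$ we have $v_x^2\to0$, and at an infinite end $v_x^2$ is integrable. Hence $W\ge0$ at points arbitrarily close to the left end, and $W\le0$ at points arbitrarily close to the right end. Integration between such points bounds $\int v^{1-k}|Q|^j\,dx$.
\end{proof}

Since $|(v^{5/3})_x|\lesssim v\hat\tau^{1/3}$, the lemma and H\"older's inequality imply
\begin{equation}\label{eq:height}
v(x)^{5/3}\lesssim D^{\frac1{3k}}\,m(x)^{1-\frac1{3k}}\qquad\text{for }k=\alpha+1 .
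\end{equation}

We also need a local version. Given $\rho\in\R$ and $d>0$, let $\chi$ be smooth and non-decreasing, with $\{\chi>0\}=(\rho,\infty)$, $\chi=1$ on $[\rho+d,\infty)$ and $|\chi^{(i)}|\lesssim d^{-i}$ for $i\le3$. Put $N=9(\alpha+1)$ and $\psi=\chi^N$. On $(\rho,\infty)$ define
\begin{equation}\label{eq:sharp}
A=\frac{v}{d\chi},\qquad\tau_A=\frac{A^3}{v},\qquad\tau^\sharp=\frac{|vv_{xx}|A+|v_x|A^2+A^3}{v}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $v$ be a profile with $D<\infty$ and $\int_\rho^\infty v\le\mu$, and put $\tau_0=\mu^2/d^5$. For $2<k\le\alpha+1$ and $0<r\le1$ we have
\[
\int\psi v(\tau^\sharp)^k\,dx\lesssim r\int\psi v\tau\Phi(\tau)\,dx+r^{-4}\mu\tau_0^k .
\]
\end{lemma}

\begin{proof}
Let $B=\int\psi v\hat\tau^k$, $G=\int\psi v\tau_A^k$ and $S=\mu\tau_0^k$. These are finite, since $|\tau|^k\lesssim\tau\Phi(\tau)$. Lemma \ref{lem:Bernis} applied to the profile $\chi^{N/(2k+1)}v$ gives
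\[
B\lesssim\int\psi v\bigl(|\tau|^k+(\tau^\sharp)^k\bigr)\,dx .
\]
As $\tau^\sharp\lesssim\hat\tau^{2/3}\tau_A^{1/3}+\tau_A$, we obtain $B\lesssim\int\psi v\tau\Phi(\tau)+G$.

Let $g=\sup\chi^{N/(5k)}v$. Integrating the derivative of $(\chi^{N/(5k)}v)^{5/3}$, we find
\[
g^{5/3}\lesssim B^{\frac1{3k}}\mu^{1-\frac1{3k}}+d^{-1}\mu\,g^{2/3}.
\]
Since $N\ge5k$, it follows that $G\le d^{-3k}\mu g^{2k}\lesssim S+B^{2/5}S^{3/5}$. Therefore
\[
B\lesssim\int\psi v\tau\Phi(\tau)\,dx+S,\qquad\int\psi v(\tau^\sharp)^k\,dx\lesssim B^{2/3}G^{1/3}+G\lesssim B^{4/5}S^{1/5}+S .
\]
Young's inequality completes the proof.
\end{proof}

The function $\Sigma$ is constant on every parabola. On a cap with contact angle $\theta$ it equals $-\theta^2/2$. Moreover $(v_x^2/v)_x=2v_x\Sigma/v^2$. Thus, on an interval where $v$ is strictly monotone between the heights $v_0<v_1$,
\begin{equation}\label{eq:slope}
\frac{v_x^2}{v}\Big|_{v_0}=\frac{v_x^2}{v}\Big|_{v_1}+\int_{v_0}^{v_1}\frac{-2\Sigma}{v^2}\,dv .
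\end{equation}

\begin{lemma}\label{lem:Sigma}
Let $v$ be a profile with $D<\infty$ and let $\lambda>0$. In (i) and (ii), $I\subset\{v>0\}$ is an interval on which $\Sigma\le-\lambda$, and $H=\sup_Iv$.
\begin{itemize}
\item[(i)] The function $v$ has at most one critical point in $I$, and this is a maximum. For every non-increasing $g\ge0$,
\[
\int_Ig(v)\,dx\le3\lambda^{-1/2}\int_0^Hg(y)\,dy .
\]
\item[(ii)] If $\osc_I\Sigma\ge\lambda$, then $\displaystyle\int_Iv\tau\Phi(\tau)\,dx\gtrsim\frac{\lambda^{5/2}}{\log(e+H\lambda^{-3/2})}$.
\item[(iii)] Every component of $\{\Sigma<-\lambda\}$ is bounded, and at its ends $v>0$ and $\Sigma=-\lambda$.
\item[(iv)] With $\Theta=(2\sup\Sigma^-)^{1/2}$ we have $|v_x|\le\Theta$, $v^2\le2\Theta m$, and
\[
3E\le\int\Sigma^-\,dx,\qquad\Theta^5\lesssim D\log\bigl(e+\|v\|_\infty\Theta^{-3}\bigr).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) At a critical point $vv_{xx}=\Sigma<0$. So $I$ consists of at most two intervals of monotonicity. If $v_1$ is the supremum of $v$ on one of them, \eqref{eq:slope} gives
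\begin{equation}\label{eq:lowerslope}
v_x^2\ge2\lambda(1-v/v_1)
\end{equation}
there. Hence $|\{x\in I:v\le y\}|\le3\lambda^{-1/2}\min\{y,H\}$, which implies the claim.

(ii) For every $W>0$ we have $|\tau|\le v\tau\Phi(\tau)/W+\Phi^{-1}(W/v)$. Moreover $\Phi^{-1}(y)\lesssim\min\{y,y^{1/\alpha}\}$ for $y\ge0$. Since $\alpha>1$, part (i) gives
\[
\lambda\le\int_I|\tau|\,dx\le\frac1W\int_Iv\tau\Phi(\tau)\,dx+C\lambda^{-1/2}W\log(e+H/W).
\]
For $W=c\lambda^{3/2}/\log(e+H\lambda^{-3/2})$ with $c$ small, the last term is at most $\lambda/2$.

(iii) Otherwise $v\to0$ at one end of the component, and $\liminf v_x^2\ge2\lambda$ there by \eqref{eq:lowerslope}. This contradicts $v\in C^1(\R)\cap H^1(\R)$ and $v\ge0$.

(iv) The last estimate, and in particular $\Theta<\infty$, follows from (ii) and (iii). To bound $v_x$ at a given point, apply \eqref{eq:slope} up to the next critical point in the direction of increasing $v$. Then $v^2=2\int_{-\infty}^x vv_x\le2\Theta m$. Finally, integrate $\frac32v_x^2=(vv_x)_x-\Sigma$ over each component of $\{v>0\}$.
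\end{proof}

\section{Existence of weak solutions}\label{sec:existence}

We use a time discretisation with a lifted mobility and impose non-negativity as a constraint. Minimising movements were used for power-law films in \cite{GJL}, and an obstacle problem was used for the Newtonian equation by \textsc{Gr\"un} \cite{Gr}. Let $k=\alpha+1$ and $k'=k/\alpha$.

\begin{proposition}\label{prop:existence}
There exists a weak solution.
\end{proposition}

\begin{proof}
(i) The scheme. Let $h>0$ be small and $\eps=h^{1/(6k)}$. We work on the circle obtained from $[-1/\eps,1/\eps]$ and start from $u^0=u_0$. Given $u^{n-1}\ge0$, put $\tilde u=u^{n-1}+\eps$, so that $\int\tilde u=M+2$. Let $\Psi(y)=\int_0^y\Phi^{-1}$. We define $(u^n,j^n)\in H^1\times H^2$ as a minimiser of the convex and coercive functional
\[
\frac12\int v_x^2\,dx+h\int\tilde u\,\Psi(j/\tilde u^2)\,dx\qquad\text{subject to}\quad v=u^{n-1}-hj_x\ge0 .
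\]
Let $\tau^n=\Phi^{-1}(j^n/\tilde u^2)$. Adding constants to $j^n$ shows that $\tau^n/\tilde u=-P_x$ for a periodic $P\in C^1$. The variational inequality reads
\[
\int u^n_x(v-u^n)_x\,dx\ge\int P\,(v-u^n)\,dx\qquad\text{for all }0\le v\in H^1\text{ of mass }M .
\]
After adding a constant to $P$ we obtain $-u^n_{xx}\ge P$ as distributions, with equality on $\{u^n>0\}$. Thus $u^n$ is semiconcave and hence differentiable at its zeros, so that $u^n\in C^1$. On $\{u^n>0\}$ we have $\tau^n=\tilde u\,u^n_{xxx}$. The choice $v=u^{n-1}$ gives
\begin{equation}\label{eq:discrete}
E(u^n)+h\int\tilde u\,\tau^n\Phi(\tau^n)\,dx\le E(u^{n-1}).
\end{equation}

(ii) Compactness. By \eqref{eq:discrete} the functions $u^n$ are bounded in $H^1$ and in $L_\infty$. Moreover
\begin{equation}\label{eq:flux}
|j^n|^{k'}\lesssim\tilde u^{2k'-1}\cdot\tilde u\,\bigl(1+\tau^n\Phi(\tau^n)\bigr).
\end{equation}
So the flux is bounded in $L_{k'}$ on time intervals of bounded length. Testing the scheme with a mollifier of width $r\le1$, we find for $|n-l|h\le1$ that
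\[
\|u^n-u^l\|_\infty\lesssim r^{1/2}+r^{-2}(|n-l|h)^{1/k},\quad\text{and hence}\quad\|u^n-u^l\|_\infty\lesssim(|n-l|h)^{1/(5k)}.
\]
In particular $u^n\le\tilde u\le u^n+2\eps$ for small $h$. By \eqref{eq:discrete} and Lemma \ref{lem:Bernis}, the sum $\sum_nh\int u^n\hat\tau[u^n]^k\,dx$ is bounded.

Let $u_h,\tilde u_h,j_h$ be the piecewise constant interpolants. Along a subsequence, $u_h$ and $\tilde u_h$ converge locally uniformly to a continuous function $u\in L_\infty(0,\infty;H^1\cap L_1)$ with $u(0)=u_0$. Also $j_h\rightharpoonup j$ in $L_{k',\mathrm{loc}}$, and $u_t+j_x=0$. By \eqref{eq:flux}, $j=0$ almost everywhere on $\{u=0\}$. Locally in $\mathcal P=\{t>0,\,u>0\}$ the third derivatives of $u_h$ converge weakly in $L_k$. By interpolation, the first and second derivatives converge strongly there.

(iii) Identification of the flux. Let $0\le\xi\in C_c^\infty(\mathcal P)$ and let $\bar u_h$ be the piecewise affine interpolant. We multiply $\partial_t\bar u_{h,x}=-j_{h,xx}$ by $\xi u_{h,x}$ and use $(u_{h,x}-\bar u_{h,x})\,\partial_t\bar u_{h,x}\ge0$. This gives
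\[
\iint j_h\,(\xi u_{h,x})_{xx}\le\frac12\iint\xi_t\,\bar u_{h,x}^2 .
\]
Mollification in $x$ shows that $(u,j)$ satisfies the same relation with equality. Hence
\[
\limsup_{h\to0}\iint\xi j_hu_{h,xxx}\le\iint\xi ju_{xxx}.
\]
Since $j_h=\tilde u_h^2\Phi(\tilde u_hu_{h,xxx})$ on $\supp\xi$, Minty's argument yields $j=u^2\Phi(uu_{xxx})$ in $\mathcal P$.

(iv) Contact angle. By lower semicontinuity, $u(\tau^2+|\tau|^k+\hat\tau^k)$ is integrable over $\mathcal P$. In particular $D\in L_1(0,\infty)$. We have $|(u^{2-k}|u_x|^{3k-1})_x|\lesssim u\hat\tau^k$, and every component of $\{u(t)>0\}$ contains a critical point. Hence $|u_x|^{3k-1}\le C(t)\,u^{k-2}$ for almost every $t$. As $k>2$, this shows that $u(t)\in C^1(\R)$.
\end{proof}

\section{Energy identity and finite speed of propagation}\label{sec:fsp}

From now on $u$ is an arbitrary weak solution. With $k=\alpha+1$, both $|J|$ and $|J|^{k'}$ are bounded on $(0,T)\times\R$ by a multiple of the integrable function $u(1+\tau\Phi(\tau))$. Testing the equation with cut-off functions, we see that mass is conserved and that $\int_{|x|>R}u(t)\to0$ as $R\to\infty$, uniformly for $t\le T$. By the $H^1$-bound, also $u(t,x)\to0$ as $|x|\to\infty$, uniformly for $t\le T$. For almost every $x$ the functions
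\begin{equation}\label{eq:labels}
m_-(t,x)=\int_{-\infty}^xu,\quad m_+(t,x)=\int_x^\infty u\qquad\text{satisfy}\qquad\partial_tm_\pm=\pm J
\end{equation}
and are absolutely continuous in $t$.

\begin{proposition}\label{prop:energy}
If $\psi\in C^2(\R)$ is bounded together with $\psi'$ and $\psi''$, then for all $t>0$
\begin{equation}\label{eq:localenergy}
\frac12\int\psi u_x^2\,dx\,\Big|_0^t=-\int_0^t\!\!\int_{\{u>0\}}J\,(\psi u_x)_{xx}\,dx\,dt' .
\end{equation}
In particular $E$ is absolutely continuous and $\dot E=-D$.
\end{proposition}

\begin{proof}
Let $g$ be smooth with $g=0$ on $(-\infty,1]$ and $g'=1$ on $[2,\infty)$. Put $g_\eta(y)=\eta g(y/\eta)$ and $v=g_\eta(u)$. Then $v$ has compact support in $[0,t]\times\R$. By Lemma \ref{lem:Bernis}, on $\{u\ge\eta/2\}$ we have $u_x\in L_{3k}$, $u_{xx}\in L_{3k/2}$ and $u_{xxx}\in L_k$, while $J\in L_{k'}$. Mollification in $x$ therefore justifies first $v_t=-(g_\eta'J)_x+g_\eta''u_xJ$ and then
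\[
\frac12\int\psi v_x^2\,dx\,\Big|_0^t=-\int_0^t\!\!\int J\bigl(g_\eta'\,(\psi v_x)_{xx}+g_\eta''\,u_x(\psi v_x)_x\bigr)\,dx\,dt' .
\]
We have $|g_\eta^{(i)}(u)|\lesssim u^{1-i}$ for $i=1,2,3$, and $u$ is bounded. So the integrand is bounded by a multiple of
\[
u|\Phi(\tau)|(1+|\tau|+\hat\tau)\lesssim u(1+|\tau|^k+\hat\tau^k),
\]
uniformly in $\eta$. Dominated convergence as $\eta\to0$ gives \eqref{eq:localenergy}.
\end{proof}

The next argument follows the energy method of \cite{B2,AG04}. It loses an arbitrarily small power, because Lemma \ref{lem:Bernis} fails for the Newtonian exponent $k=2$.

\begin{proposition}\label{prop:fsp}
For every $\eps\in(0,1)$ there is $C_\eps$ with the following property. Suppose that $u_0=0$ on $(\rho,\infty)$ and that $m_+(t,\rho)\le\mu$ for $t\le T$. If
\[
d^5\ge\mu^2\qquad\text{and}\qquad d^{7-5\eps}\ge C_\eps T\mu^{3-2\eps},
\]
then $u=0$ on $[0,T]\times[\rho+2d,\infty)$.
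\end{proposition}

\begin{proof}
We use the notation \eqref{eq:sharp} with $v=u(t)$, and $\tau_0=\mu^2/d^5\le1$. Put $\lambda=\mu/d^3$. Then $\lambda A\le(\tau_0\tau_A)^{1/2}\le\tau_0+\tau^\sharp$. By \eqref{eq:localenergy} and \eqref{eq:TF},
\[
\frac{d}{dt}\int\psi\bigl(\tfrac12u_x^2+\lambda u\bigr)dx+\int\psi u\tau\Phi(\tau)\,dx\le C\int\psi u|\Phi(\tau)|(\tau^\sharp+\tau_0)\,dx .
\]
For $y\ge0$ we have $|\Phi(\tau)|y\le\frac12\tau\Phi(\tau)+y\Phi(2y)$. Choose $\kappa\in(2,\alpha+1]$ with $4(\kappa-2)\le\eps$, and note that $(\tau^\sharp)^2\le\tau_0^2+\tau_0^{2-\kappa}(\tau^\sharp)^\kappa$. Thus the right-hand side is at most
\[
\frac12\int\psi u\tau\Phi(\tau)\,dx+C\mu\tau_0^2+C\int\psi u\bigl(\tau_0^{2-\kappa}(\tau^\sharp)^\kappa+(\tau^\sharp)^{\alpha+1}\bigr)dx .
\]
We apply Lemma \ref{lem:local} with exponent $\kappa$ and $r=c\tau_0^{\kappa-2}$, and with exponent $\alpha+1$ and $r=c$. For small $c$ the dissipation is absorbed, and the remainder is bounded by $C\mu\tau_0^{2-\eps}$. Integration in time gives
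\[
\sup_{t\le T}m_+(t,\rho+d)\le C\,T\mu^{3-2\eps}d^{5\eps-7}\cdot\mu\le\mu/8,
\]
provided that $C_\eps$ is large. The hypotheses are therefore satisfied again by $(\rho+d,\,d/2,\,\mu/8)$. The claim follows by iteration.
\end{proof}

By symmetry the same holds on the left. Taking $\mu=M$ completes the proof of Theorem \ref{th:existence}. We also obtain the exponent in Tanner's law. Let $R(t)$ be the smallest number $R\ge1$ such that $u=0$ on $[0,t]\times\{|x|\ge R\}$.

\begin{corollary}\label{cor:rough}
As $t\to\infty$ we have $R(t)\le t^{1/7+o(1)}$ and $E(t)=t^{-3/7+o(1)}$.
\end{corollary}

\begin{proof}
The first bound is Proposition \ref{prop:fsp} with $\mu=M$. For an interval $I=[c_-,c_+]$, integration by parts and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Poincare}
\int_Iu\,dx\le|I|\,\frac{u(c_-)+u(c_+)}2+\Bigl(\frac{|I|^3E}{6}\Bigr)^{1/2}.
\end{equation}
Hence $E\ge6M^2/(2R)^3$. By Lemma \ref{lem:Sigma}(iv) we have $\Theta^2\ge3E/R\gtrsim R^{-4}$. Since $u$ is bounded, the same lemma gives
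\[
-\dot E\gtrsim\frac{(E/R(T))^{5/2}}{\log T}\qquad\text{on }(0,T),\quad T\ge2 .
\]
So $E(T)\lesssim R(T)^{5/3}(T^{-1}\log T)^{2/3}$.
\end{proof}

\section{A sharp lower bound for the dissipation}\label{sec:sharp}

We begin with the one-dimensional inequality that determines the constant. Let
\[
f(y)=\tfrac23\,y^{-1/3},\qquad0<y\le1 .
\]
Then $\int_0^1f=1$ and $f\in L_2(0,1)$. In the application, $y$ is a normalised logarithm of the height and $\phi^{2/5}$ is a normalised slope. The extremal $\phi=y^{5/6}$ is Voinov's profile, for which the cube of the slope is linear in $y$.

\begin{lemma}\label{lem:variational}
Let $0\le\phi\in H^1(0,1)$ with $\phi(0)=0$ and $\phi(1)=1$, and let $z\in(0,1]$. Put
\[
Z=\frac13\int_z^1f\,(\phi^{6/5})'\,dy,\qquad\Delta=\frac4{25}\int_0^1(\phi')^2\,dy-\frac Z2 .
\]
Then $\Delta\ge\frac2{25}z^{2/3}$ and $|Z-\frac13|\lesssim\Delta+\Delta^{1/2}$.
\end{lemma}

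\begin{proof}
Write $\phi=y^{5/6}B$, $\beta=B(z)$ and $\mathcal R=\frac4{25}\int_z^1y^{5/3}(B')^2\,dy$. We have $\int_0^z(\phi')^2\ge\beta^2z^{2/3}$. Integration by parts gives
\begin{align}
\frac4{25}\int_z^1(\phi')^2\,dy&=\mathcal R+\frac1{45}\int_z^1y^{-1/3}B^2\,dy+\frac2{15}\bigl(1-\beta^2z^{2/3}\bigr),\notag\\
Z&=\frac29\bigl(1-\beta^{6/5}z^{2/3}\bigr)+\frac2{27}\int_z^1y^{-1/3}B^{6/5}\,dy .\label{eq:Z}
\end{align}
Using $B^{6/5}\le\frac35B^2+\frac25$ and $\frac2{15}=\frac19+\frac1{45}$, we find
\begin{equation}\label{eq:Delta}
\Delta\ge\mathcal R+z^{2/3}\Bigl(\frac2{75}\beta^2+\frac19\beta^{6/5}+\frac1{45}\Bigr).
\end{equation}
Since $B(1)=1$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:B}
(1-B(y))^2\le\tfrac{75}8\,\mathcal R\,y^{-2/3},\qquad z\le y\le1 .
\end{equation}
If $\beta\le1$, then $\beta^{6/5}\ge\beta^2$, and therefore
\[
225\,z^{-2/3}\Delta\ge24(1-\beta)^2+31\beta^2+5\ge\frac{24\cdot31}{55}+5>18 .
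\]
If $\beta\ge1$, then $225\,z^{-2/3}\Delta\ge36$ by \eqref{eq:Delta}. This proves the first claim. The second follows on inserting \eqref{eq:B} into \eqref{eq:Z}, because $\mathcal R$, $z^{2/3}$ and $\beta^{6/5}z^{2/3}$ are bounded by $C\Delta$.
\end{proof}

\medskip

\textsc{The scales.} Let $T$ be large and $L=\frac57\log T$. By Corollary \ref{cor:rough} we can choose $\delta=\delta(T)\to0$ with $\delta\ge L^{-1/2}$ such that
\begin{equation}\label{eq:rough}
R(t)\le t^{1/7}T^{\delta^2},\qquad T^{-\delta^2}\le t^{3/7}E(t)\le T^{\delta^2}\qquad\text{for }\sqrt T\le t\le T .
\end{equation}
We put $\gamma=\delta^{1/2}$, $\nu=\delta^{1/20}$ and $t_0=T^{1-\delta}$, and we consider times $t\in[t_0,T]$. The symbol $o(1)$ refers to $T\to\infty$ and is uniform in $t$ and $x$. The symbol $O(\delta)$ denotes a quantity bounded by a numerical multiple of $\delta$ for large $T$. Constants and fixed powers of $L$ or $\nu$ are of the form $T^{O(\delta)}$. The \emph{level} of a height $u$ and the \emph{label} of a mass $m$ are
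\[
y=\frac{\log(T^{6/7}u)}{L},\qquad z=\frac{\log(T^{10/7}m)}{2L}.
\]
If $u^2/m=T^{-2/7+O(\delta)}$, then $y=z+O(\delta)$.

\medskip

\textsc{The width of the droplet.} Let
\[
F(m)=c_T\,\frac{f(z)}{2Lm}\quad\text{if }\gamma\le z\le1-\gamma,\qquad F(m)=0\quad\text{otherwise},
\]
where $c_T=1+o(1)$ is such that $\int F\,dm=1$. Then $F(m_\pm)\,u\,dx$ are probability measures. We define
\[
\ell_\pm=\pm\int x\,F(m_\pm)\,u\,dx,\qquad\ell=\ell_-+\ell_+ .
\]
With $\mathcal F(m)=\int_0^mF$ we have $\ell_+=\int_0^\infty\mathcal F(m_+)\,dx-\int_{-\infty}^0(1-\mathcal F(m_+))\,dx$, and similarly for $\ell_-$. By \eqref{eq:labels} the functions $\ell_\pm$ are absolutely continuous, and
\[
V_\pm:=\dot\ell_\pm=\pm\int F(m_\pm)\,J\,dx .
\]

Let $m^*=e^{-2L\gamma}$ be the mass with label $1-\gamma$. The \emph{core} is the interval
\[
\mathcal C=[c_-,c_+]=\{x:\ m_-\ge m^*\text{ and }m_+\ge m^*\}.
\]
Clearly $\pm c_\pm\le\ell_\pm$. Integrating $(u^{3/2})_x$ gives $u^3\lesssim Em_\pm$. Hence \eqref{eq:Poincare} implies
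\begin{equation}\label{eq:core}
E\ell^3\ge E|\mathcal C|^3\ge(1-o(1))\,6M^2 .
\end{equation}
Finally we introduce the angle $\vartheta$ and the \emph{excess dissipation} $X$ by
\[
\vartheta^2=\frac{6E}{\ell},\qquad X=D-\frac{\vartheta^2}2\,(V_-+V_+).
\]
For a parabola of width $\ell$, $\vartheta$ is the contact angle. By construction,
\begin{equation}\label{eq:Ydot}
\frac{d}{dt}\log(E\ell^3)=-\frac XE .
\end{equation}
From \eqref{eq:rough}, \eqref{eq:core}, the bounds $\ell\le2R$ and $M/(2R)\le\max u\lesssim E^{1/3}$, and Lemma \ref{lem:Sigma}(iv) we obtain
\begin{equation}\label{eq:sizes}
\begin{gathered}
E=T^{-3/7+O(\delta)},\qquad\ell,\,R=T^{1/7+O(\delta)},\qquad\max u=T^{-1/7+O(\delta)},\\
\vartheta=T^{-2/7+O(\delta)},\qquad DL\gtrsim\Theta^5\ge T^{-10/7-O(\delta)} .
\end{gathered}
\end{equation}

We can now state the main result of this section.

\begin{proposition}\label{prop:key}
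There is a constant $C$, and for every $\eta>0$ there is $c_\eta>0$, such that the following holds for all sufficiently large $T$ and almost all $t\in[t_0,T]$.
\begin{itemize}
\item[(i)] $X\ge-\eta D$ and $|V_\pm|+\vartheta^3/L\le CD/\vartheta^2$.
\item[(ii)] If $X\le c_\eta D$, then $\Bigl|V_\pm-\dfrac{\vartheta^3}{3L}\Bigr|\le\eta\,\dfrac{\vartheta^3}{L}$ and $E\ell^3\le6M^2e^\eta$.
\end{itemize}
\end{proposition}

\begin{proof}
We fix a time at which $u$ is a profile with $D<\infty$. Estimates are written for the left side, with $m=m_-$; those for the right side follow by reflection. Recall that $u\tau^2\le u\tau\Phi(\tau)$.

\medskip

\emph{Step 1: The flux is essentially Newtonian.} For a measurable set $G\subset\R$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\int_GFu^2|\tau|\,dx\le c_T\Bigl(\int_Gu\tau^2\,dx\Bigr)^{1/2}\Bigl(\frac1L\int_{z(G)\cap[\gamma,1-\gamma]}f^2\,\frac{u^2}{2m}\,dz\Bigr)^{1/2}.
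\end{equation}
Since $u^2/(2m)\le\Theta\lesssim(DL)^{1/5}$, it follows that $\int Fu^2|\tau|\,dx\lesssim D^{3/5}L^{-2/5}$.

Let $k=\alpha+1$ and let $m_*=T^{-\frac{10}7(1-\gamma)}$ be the mass with label $\gamma$. By H\"older's inequality, the bound $F\lesssim1/m$ and \eqref{eq:height},
\[
\int Fu^2|\tau|^\alpha\,dx\lesssim D^{1-\frac1k}\Bigl(\int_{m_*}^\infty D^{\frac15}m^{-\frac{2k+1}5}\,dm\Bigr)^{\frac1k}\lesssim D\,\bigl(D^4m_*^{2k-4}\bigr)^{-\frac1{5k}} .
\]
By \eqref{eq:sizes} the last expression is at most $D\,T^{4/7+O(\delta)-c\gamma}$ with $c=c(\alpha)>0$. This is $o(D/\vartheta^2)$, because $\delta=o(\gamma)$. Moreover, \eqref{eq:Phi} implies $|\Phi(\tau)-\tau|\le\eps|\tau|+C_\eps|\tau|^\alpha$ for every $\eps>0$. Therefore
\begin{equation}\label{eq:V}
V_-=-\int Fu^2\tau\,dx+o\bigl(D^{3/5}L^{-2/5}+D/\vartheta^2\bigr),\qquad|V_\pm|\lesssim\Bigl(\Bigl(\frac{\vartheta^5}{DL}\Bigr)^{2/5}+o(1)\Bigr)\frac D{\vartheta^2}.
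\end{equation}
Thus there is a constant $K$ such that $DL\ge K\vartheta^5$ implies $X\ge D/2$ as well as (i). Taking $c_\eta<1/2$, we may assume from now on that
\begin{equation}\label{eq:regime}
DL\le K\vartheta^5,\qquad\text{and hence}\qquad\Theta\lesssim\vartheta .
\end{equation}
In particular $u^2\le2\Theta m$ shows that $y\le z+O(\delta)$ at every point of $\{u>0\}$.

\medskip

\emph{Step 2: The energy sits in the bulk.} Let $H_1=T^{-1/7-K_0\delta}$, with a numerical constant $K_0$ to be chosen. Let $\lambda\ge1/T$. By Lemma \ref{lem:Sigma}(ii) and (iii), at most $CDL\lambda^{-5/2}$ components of $\{\Sigma<-\lambda\}$ meet $\{\Sigma<-2\lambda\}$. By Lemma \ref{lem:Sigma}(i), each of them meets $\{u\le H_1\}$ in a set of measure at most $3H_1\lambda^{-1/2}$. Hence
\[
\int_{\{u\le H_1\}}\Sigma^-\,dx\lesssim\frac RT+\int_0^\infty\min\{R,\,DLH_1\lambda^{-3}\}\,d\lambda\lesssim\frac RT+R^{2/3}(DLH_1)^{1/3}.
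\]
In view of \eqref{eq:sizes} and \eqref{eq:regime} we can fix $K_0$ such that this is $o(E)$ and $H_1=o(\max u)$.

Let $\theta^2/2$ be the maximum of $\Sigma^-$ over $\{u\ge H_1\}$, attained at $x_0$. Lemma \ref{lem:Sigma}(iv) gives
\begin{equation}\label{eq:bulk}
\vartheta^2\ell=6E\le(1+o(1))\,\theta^2\,|\{u\ge H_1\}| .
\end{equation}
On $\{u\ge H_1\}$ we have $m_\pm\ge H_1^2/(2\Theta)>m^*$, so this set lies in $\mathcal C$. Together with $\theta\le\Theta\lesssim\vartheta$ we conclude that
\begin{equation}\label{eq:q}
1\lesssim q:=\vartheta^2/\theta^2\le1+o(1).
\end{equation}
Thus $\theta$, $\vartheta$, $\Theta$ and $(DL)^{1/5}$ are all comparable. With \eqref{eq:V} this proves the second part of (i).

\medskip

\emph{Step 3: Flanks.} Put $\omega=(2\Sigma^-)^{1/2}/\theta$. Let $I\subset\{\omega\ge\nu\}$ be an interval on which the level varies by at most $3\gamma$. Lemma \ref{lem:Sigma}(i) gives $\int_Iu^{-1}dx\lesssim L\gamma/(\nu\theta)$. Since $\osc_I\Sigma\le(D\int_Iu^{-1}dx)^{1/2}$, we obtain
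\begin{equation}\label{eq:osc}
\osc_I\omega^2\lesssim(\gamma/\nu)^{1/2}=o(\nu^2).
\end{equation}
So $\omega$ is constant on $I$ up to a factor $1+o(1)$.

By Lemma \ref{lem:Sigma}, the closure of a component of $\{\omega>\nu\}$ consists of one or two maximal intervals on which $u$ is monotone. We call them \emph{flanks} and parametrise them by the level $y\in[y_1,y_2]$. At the lower end of a flank $\omega=\nu$.

We claim that $y_1\ge0$. Beyond the lower end, $u$ keeps decreasing until $\omega$ reaches the value $\nu/2$, by Lemma \ref{lem:Sigma}(i) and (iii). If $y_1<0$, this happens at heights below $T^{-6/7}$. Then Lemma \ref{lem:Sigma}(ii) gives $D\gtrsim(\nu\theta)^5/(\delta L)$, which contradicts \eqref{eq:regime} because $\delta=o(\nu^5)$.

In terms of levels, \eqref{eq:slope} reads
\begin{equation}\label{eq:average}
u_x^2(y)=e^{-L(y'-y)}u_x^2(y')+\int_y^{y'}Le^{-L(\xi-y)}\bigl(-2\Sigma(\xi)\bigr)\,d\xi .
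\end{equation}
We take $y'=y+\gamma$ and use \eqref{eq:osc}, $|u_x|\lesssim\theta$ and $e^{-L\gamma}=o(\nu^2)$. It follows that on every flank
\begin{equation}\label{eq:ux}
|u_x|=(1+o(1))\,\theta\omega\qquad\text{for }y\le y_2-\gamma .
\end{equation}
Since $u\tau^2\,dx=L^{-1}|u_x|\Sigma_y^2\,dy$, we deduce that
\begin{equation}\label{eq:flankD}
\mathsf d_{\mathrm{fl}}:=\frac L{\theta^5}\int_{\mathrm{flank}}u\tau^2\,dx\ge(1-o(1))\,\frac4{25}\int_{[y_1,\,y_2-\gamma]}\bigl|\partial_y\omega^{5/2}\bigr|^2dy .
\end{equation}
By the Cauchy--Schwarz inequality, \eqref{eq:osc} and $y_1\ge0$, every point of the flank satisfies
\begin{equation}\label{eq:flankomega}
\omega\le\bigl(\tfrac{25}4\,\mathsf d_{\mathrm{fl}}\,y\bigr)^{1/5}+o(1).
\end{equation}

\medskip

\emph{Step 4: The main flank.} We call the component of $\{u\ge H_1\}$ that contains $x_0$ the \emph{main drop}. Its levels are $1+O(\delta)$. By \eqref{eq:osc} and continuity, $\omega=1+o(1)$ on it. The main drop contains a critical point $x_c$ of $u$. So the component of $\{\omega>\nu\}$ around it has two flanks, which meet at $x_c$. Let $[x_1,x_c]$ be the left one, with levels $[y_1,y_2]$. Then $y_2=1+O(\delta)$, and $y_1<1-2\gamma$ by \eqref{eq:osc}. Since $x_c\in\mathcal C$, only points $x<x_c$ contribute to $V_-$.

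Let $z_1$ be the label of $m(x_1)$. Then $z_1\ge y_1-O(\delta)$, so that
\[
\bar z:=\min\{z_1+2\gamma,\,1\}\ge\gamma .
\]
Let $\Pi$ be the part of the flank where $\bar z\le y\le1-2\gamma$; it may be empty. On the flank we have $m=m(x_1)+\int u\,u_x^{-1}\,du$. For a point of $\Pi$ at level $y$, the term $m(x_1)$ and the contribution of the levels below $y-\gamma$ are $o(u^2/\theta)$, by \eqref{eq:ux}. Hence \eqref{eq:osc} and \eqref{eq:ux} give
\[
m=(1+o(1))\frac{u^2}{2\theta\omega},\qquad z=y+O(\delta),\qquad Fu^2=(1+o(1))\,\frac\theta L\,f(y)\,\omega\qquad\text{on }\Pi .
\]
The other points of the flank have labels in $[z_1,z_1+3\gamma]$ or above $1-3\gamma$. By \eqref{eq:CS} they contribute $o(\theta^3/L)$ to $\int Fu^2|\tau|\,dx$.

Extend $\omega^{5/2}$ from $[y_1,1-2\gamma]$ to $[0,1]$ by constants. The resulting function attains its minimum $\nu^{5/2}$ at $0$. By \eqref{eq:osc} it has the value $1+o(1)$ at $1$, and by \eqref{eq:flankD} it is bounded in $H^1(0,1)$. Let $\phi$ be obtained from it by the affine change of values that gives $\phi(0)=0$ and $\phi(1)=1$. Since $-\tau\,dx=\theta^2\omega\omega_y\,dy$ and $f\in L_2$, we arrive at
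\begin{equation}\label{eq:mainflank}
\frac L{\theta^5}\int_{x_1}^{x_c}u\tau^2\,dx\ge\frac4{25}\int_0^1(\phi')^2\,dy-o(1),\qquad-\frac L{\theta^3}\int_{x_1}^{x_c}Fu^2\tau\,dx=Z+o(1).
\end{equation}
Here $Z$, and $\Delta$ below, are the quantities of Lemma \ref{lem:variational} for $\phi$ and $\bar z$.

\medskip

\emph{Step 5: The fluid beyond the main flank.} Let
\[
\mathsf d=\frac L{\theta^5}\int_{-\infty}^{x_1}u\tau^2\,dx .
\]
Consider a point $x<x_1$ with $u_x(x)>0$ and level $y$. Move to the right until $u_x$ vanishes, or the level $y+\gamma$ is reached, or $x_1$ is reached, and apply \eqref{eq:average}. In each case the first term on the right-hand side is $o(\theta^2)$; at $x_1$ this follows from \eqref{eq:ux}. The points on the way either satisfy $\omega\le\nu$ or lie on a flank contained in $(-\infty,x_1]$. By \eqref{eq:flankomega},
\[
u_x(x)/\theta\le\bigl(\tfrac{25}4\,\mathsf d\,y_+\bigr)^{1/5}+o(1).
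\]
Recall that $y\le z+O(\delta)$, that $z$ is non-decreasing in $x$, and that $u^2=2\int_{-\infty}^x u_x\,u$. Thus
\[
\frac{u^2}{2m}\le\theta\Bigl(\bigl(\tfrac{25}4\,\mathsf d\,z\bigr)^{1/5}+o(1)\Bigr)\qquad\text{for }x<x_1\text{ with }z\ge\gamma .
\]
We insert this into \eqref{eq:CS} and use
\[
\int_0^{\bar z}f^2z^{1/5}\,dz=\tfrac56\,\bar z^{8/15},\qquad\tfrac56\bigl(\tfrac{25}4\bigr)^{1/5}<1.21 .
\]
This gives
\begin{equation}\label{eq:outer}
\frac L{\theta^3}\int_{-\infty}^{x_1}Fu^2|\tau|\,dx\le1.1\,\mathsf d^{3/5}\bar z^{4/15}+o(1)\le\frac53\,\mathsf d+\frac3{25}\,\bar z^{2/3}+o(1).
\end{equation}
In the last step we used Young's inequality in the form
\[
\mathsf d^{3/5}\bar z^{4/15}\le\tfrac32\,\mathsf d+\bigl(\tfrac25\bigr)^{5/2}\bar z^{2/3}.
\]

\medskip

\emph{Step 6: Conclusion.} We attach the index $\pm$ to the quantities of the two sides and put
\[
\mathsf D_\pm=\mathsf d_\pm+\frac4{25}\int_0^1(\phi_\pm')^2\,dy\ge\frac4{25},\qquad\mathsf V_\pm=\frac{LV_\pm}{\theta^3}.
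\]
By \eqref{eq:mainflank} we have $\mathsf D_-+\mathsf D_+\le LD/\theta^5+o(1)$. Combining \eqref{eq:V}, \eqref{eq:mainflank} and \eqref{eq:outer} with Lemma \ref{lem:variational}, we obtain
\begin{gather}
\mathsf D_\pm-\frac{\mathsf V_\pm}2\ge\Delta_\pm+\frac{\mathsf d_\pm}6-\frac3{50}\,\bar z_\pm^{2/3}-o(1)\ge\frac{\Delta_\pm}4+\frac{\mathsf d_\pm}6-o(1),\notag\\
\bigl|\mathsf V_\pm-\tfrac13\bigr|\lesssim\Delta_\pm+\Delta_\pm^{1/2}+\mathsf d_\pm^{3/5}+o(1).\label{eq:Vclose}
\end{gather}
Together with \eqref{eq:q}, the first line yields
\begin{align*}
\frac{LX}{\theta^5}&\ge\sum_\pm\Bigl(q\bigl(\mathsf D_\pm-\tfrac12\mathsf V_\pm\bigr)+(1-q)\mathsf D_\pm\Bigr)-o(1)\\
&\ge c\,\Bigl(|1-q|+\sum_\pm(\Delta_\pm+\mathsf d_\pm)\Bigr)-o(1).
\end{align*}
As $D$ is comparable to $\theta^5/L$, this completes the proof of (i).

Now suppose that $X\le c_\eta D$. Then $|1-q|$, $\Delta_\pm$, $\mathsf d_\pm$ and $\bar z_\pm^{2/3}$ are at most $Cc_\eta+o(1)$. For small $c_\eta$ the claim on $V_\pm$ follows from \eqref{eq:Vclose}, and moreover $\bar z_\pm\le1/2$. Thus the mass beyond each main flank is at most $T^{-5/7}$, and there $u^2\le2\Theta T^{-5/7}<H_1^2$. So $\{u\ge H_1\}$ coincides with the main drop. By \eqref{eq:bulk} its length $\ell_0$ is at least $(1-o(1))\,q\ell$.

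Let $H=\max u$. On the main drop, \eqref{eq:slope} gives $u_x^2=(1+o(1))\,\theta^2(1-u/H)$. Since $H_1=o(H)$, it follows that
\[
\ell_0=(1+o(1))\frac{4H}\theta,\qquad M\ge(1-o(1))\frac{8H^2}{3\theta}=(1-o(1))\frac{\theta\ell_0^2}6 .
\]
Hence $E\ell^3=q\theta^2\ell^4/6\le(1+o(1))\,q^{-3}\,6M^2$. This proves (ii) for sufficiently small $c_\eta$.
\end{proof}

\section{The spreading law}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We keep the notation of Section \ref{sec:sharp} and put
\[
Y=\log\frac{E\ell^3}{6M^2},\qquad t_1=T^{1-\delta/2}.
\]
By \eqref{eq:rough} and $\delta\ge L^{-1/2}$ we have $R(t_1)=o(s(T))$.

\medskip

(i) Relaxation to a parabola. Fix $\eta>0$. By \eqref{eq:Ydot} and Proposition \ref{prop:key}(ii),
\[
\dot Y\le c_\eta\,\frac d{dt}\log E\le0\qquad\text{almost everywhere on }\{Y>\eta\}.
\]
From \eqref{eq:rough} we get
\[
Y(t_0)\le4\delta^2\log T+C,\qquad\log\frac{E(t_0)}{E(t_1)}\ge\Bigl(\frac3{14}\delta-2\delta^2\Bigr)\log T .
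\]
Since $\delta\to0$ and $\delta\log T\to\infty$, for large $T$ the function $Y$ cannot stay above $\eta$ on all of $[t_0,t_1]$. Once it is at most $\eta$, it remains so. In view of \eqref{eq:core} we conclude that
\begin{equation}\label{eq:Ysmall}
Y=o(1),\qquad\ell-|\mathcal C|=o(\ell)\qquad\text{on }[t_1,T].
\end{equation}

\medskip

(ii) The speed. By Proposition \ref{prop:key}(i), the positive part of $X$ satisfies $X^+\le X+o(1)D$. For fixed $j>0$ we use \eqref{eq:Ydot}, \eqref{eq:Ysmall}, the monotonicity of $E$ and an integration by parts to find
\begin{equation}\label{eq:excess}
\int_{t_1}^TX^+E^{-1-j}\,dt\le-\int_{t_1}^T\dot YE^{-j}\,dt+o(1)\int_{t_1}^TDE^{-1-j}\,dt=o\bigl(E(T)^{-j}\bigr).
\end{equation}
Distinguishing the cases $X\le c_\eta D$ and $X>c_\eta D$ in Proposition \ref{prop:key}, we also have
\begin{equation}\label{eq:speed}
\Bigl|V_\pm-\frac{\vartheta^3}{3L}\Bigr|\le\eta\,\frac{\vartheta^3}L+C_\eta\frac{X^+}{\vartheta^2}.
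\end{equation}
On $[t_1,T]$ we know that
\[
\ell^6\vartheta^3=(6E\ell^3)^{3/2}=(1+o(1))\,216M^3,\qquad\ell^6/\vartheta^2\lesssim E^{-10/3}.
\]
We multiply \eqref{eq:speed} by $7\ell^6$, add the two signs and integrate. By \eqref{eq:excess} with $j=7/3$,
\[
\ell(T)^7-\ell(t_1)^7=\bigl(1+O(\eta)+o(1)\bigr)\,\frac{1008\,M^3T}{L}+o\bigl(\ell(T)^7\bigr).
\]
Now $1008M^3T/L=(2s(T))^7$, $\ell(t_1)\le2R(t_1)$, and $\eta$ is arbitrary. Hence
\begin{equation}\label{eq:ell}
\ell(T)=(2+o(1))\,s(T),\qquad s(T)^3E(T)\longrightarrow\tfrac34M^2 .
\end{equation}
Since $E$ is non-increasing, \eqref{eq:Ysmall} also gives $\ell\le(2+o(1))\,s(T)$ on all of $[t_1,T]$.

On this interval $\vartheta^{-2}\lesssim E^{-4/3}$, and $\vartheta^3/L\lesssim DE^{-4/3}$ by Proposition \ref{prop:key}(i). So \eqref{eq:speed} and \eqref{eq:excess} with $j=1/3$ imply
\[
\int_{t_1}^T|V_+-V_-|\,dt\le(C\eta+o(1))\,E(T)^{-1/3}.
\]
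It follows that $\ell_+-\ell_-=o(s(T))$, and therefore
\begin{equation}\label{eq:ellpm}
\ell_\pm\le(1+o(1))\,s(T)\qquad\text{on }[t_1,T].
\end{equation}

\medskip

(iii) The free boundary. For $t\in[t_1,T]$ choose $\rho(t)$ with $m_+(t,\rho(t))=T^{-5/7}$, which is the mass with label $1/2$. The probability measure $F(m_+)u\,dx$ is concentrated on $[c_+,\infty)$. Since $\int_0^{1/2}f>1/2$, it gives weight at least $1/2$ to $[\rho(t),\infty)$. Hence $\rho(t)-c_+\le2(\ell_+-c_+)$. By \eqref{eq:Ysmall} and \eqref{eq:ellpm},
\[
\rho(t)\le\ell_++(\ell-|\mathcal C|)\le(1+o(1))\,s(T).
\]
For $t\le t_1$ the support lies within distance $R(t_1)=o(s(T))$ of the origin. Thus there is $\rho=(1+o(1))\,s(T)$ such that $m_+(t,\rho)\le T^{-5/7}$ for all $t\le T$. Proposition \ref{prop:fsp} with $\mu=T^{-5/7}$, $\eps=1/2$ and $d=1$ shows that $u(T)$ vanishes on $[\rho+2,\infty)$. The same argument applies on the left, so that
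\begin{equation}\label{eq:support}
\supp u(T)\subset\bigl[-(1+o(1))\,s(T),\ (1+o(1))\,s(T)\bigr].
\end{equation}

\medskip

(iv) The profile. The functions $v_T=s(T)\,u(T,s(T)\,\cdot\,)$ have mass $M$. By \eqref{eq:ell} their energies tend to $\frac34M^2$, and by \eqref{eq:support} they are bounded in $H^1(\R)$. Every weak limit vanishes outside $[-1,1]$, has mass $M$, and has energy at most $\frac34M^2$. Such a function realises equality in \eqref{eq:Poincare} with $I=[-1,1]$. Its derivative on $I$ is therefore a multiple of $x$, and it equals $\frac{3M}4(1-x^2)_+$. Since the energies converge, the convergence is strong in $H^1(\R)$, and in particular uniform. This gives the lower bound on the extent of $\supp u(T)$ that matches \eqref{eq:support}, and the proof is complete.
\end{proof}

\end{document}
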